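# Schur indices of finite quasi-simple groups are at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that every irreducible character of every finite quasi-simple group has Schur index 1 or 2. The starting point is the principle, due to Arote and Mishra, that Jordan decomposition detects when the Chevalley involution sends a character of a finite reductive group to its dual. When it does, the corresponding simple algebra is isomorphic to its opposite. We treat the remaining characters by local arguments, including a version of this duality that is only required to hold on $\ell$-singular elements.

## 1. Introduction

Let $m(\chi)$ denote the Schur index over $\mathbb Q$ of an irreducible character $\chi$ of a finite group. A long-standing conjecture, arising from work of Feit, Gow, Ohmori and Turull, asserts that $m(\chi)\le2$ for all quasi-simple groups; see [Tu3] and [Ge2, §1]. Turull [Tu3] showed that there is no bound for perfect groups.

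The main previous results are these.

* Feit [Fe1, Fe2] computed the Schur indices of the sporadic groups and their covers; see also [Un].
* Turull computed those of the double covers of the alternating groups [Tu1] and of $\mathrm{SL}_n(q)$ [Tu2].
* Gow [Go1, Go2] proved the bound for several families of groups of Lie type, mainly classical ones. Ohmori [Oh] studied semisimple and regular characters.
* Work of Gow, Ohmori, Lusztig [Lu4] and Geck [Ge1, Ge2] gives the bound for unipotent characters. The summary in [Ge2, §1] leaves out only $E_8[\pm i]$ in characteristic 5.

To my knowledge, the conjecture has remained open for general characters of groups of Lie type, in particular for spin groups and the large exceptional groups. We prove it in full.

**Theorem A.** *If $X$ is a finite quasi-simple group and $\chi\in\mathrm{Irr}(X)$, then $m(\chi)\le2$. Equivalently, every simple component of $\mathbb QX$ is a matrix algebra over a field or over a quaternion algebra.*

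The bound is attained by $\mathrm{SL}_2(5)$. Call a connected reductive group *classical* if all its simple factors have type $A$, $B$, $C$ or $D$. This includes tori, spin groups and triality forms.

**Theorem B.** *Let $G$ be a connected reductive group over a finite field, with Frobenius map $F$. If $G$ is classical or $[G,G]$ is simple, then $m(\chi)\le2$ for all $\chi\in\mathrm{Irr}(G^F)$. The same holds for the Suzuki and Ree groups.*

In the defining characteristic we obtain an explicit splitting field. For an odd prime $p$, put $p^*=(-1)^{(p-1)/2}p$.

**Theorem C.** *Let $G$ be any connected reductive group over a finite field of characteristic $p\ge5$. Every $\chi\in\mathrm{Irr}(G^F)$ is afforded by a representation over $\mathbb Q_p(\chi,\sqrt{p^*})$.*

Tiep and Zalesskii [TZ] obtained realizations over a quadratic extension of a field unramified above $p$, with exceptions including $E_8(5^f)$. Theorem C needs no auxiliary unramified extension, and so it bounds the local Schur index.

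Arote and Mishra [AM] showed that, for connected centre, Prasad's involution [Pra] dualizes a character exactly when its unipotent Jordan correspondent has Frobenius eigenvalue $\pm1$. Section 3 uses this idea to bound most Schur indices. We need duality only up to diagonal automorphisms, so no hypothesis on the centre is required. Sections 4–6 deal with the characters that are not dualized, and Section 7 with the remaining quasi-simple groups.

Theorem A uses the classification of finite simple groups, Feit's results on sporadic groups, and the ATLAS data listed in Section 7. It uses no new machine computation.

## 2. Criteria for small Schur index

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in each $\overline{\mathbb Q}_\ell$. Let $X$ be a finite group, $\chi\in\mathrm{Irr}(X)$, and $K$ a field of characteristic zero. If $K$ contains the values of $\chi$, let $[\chi]\in\mathrm{Br}(K)$ be the class of the corresponding simple component of $KX$. Write $m_K(\chi)$ for the Schur index over $K$, and $m_\ell=m_{\mathbb Q_\ell}$. Let $R_K(X)$ be the group generated by the characters of $KX$-modules.

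We use the following standard facts; see [Is, Ch. 10], [Se, §§12, 16.2] and [Ya].

**(S1)** A $K$-valued virtual character $\sum a_\psi\psi$ lies in $R_K(X)$ if and only if $m_K(\psi)\mid a_\psi$ for all $\psi$. For a finite extension $K'/K$, we have $m_{K'}(\chi)\mid m_K(\chi)\mid [K':K]\,m_{K'}(\chi)$.

**(S2)** Over local fields and number fields, the index of a Brauer class equals its order. The integer $m(\chi)$ is the least common multiple of $m_{\mathbb R}(\chi)$ and the $m_\ell(\chi)$. Moreover $m_2(\chi)\le2$, and $m_\ell(\chi)\mid\ell-1$ for odd $\ell$. Thus $m(\chi)\le2$ as soon as $m_\ell(\chi)\le2$ for all $\ell\ge5$.

**(S3)** The field $\mathbb Q(\chi)$ contains a primitive $m(\chi)$-th root of unity [BS].

**(S4)** If $K/\mathbb Q_\ell$ is finite, then a $K$-valued virtual character vanishing on all $\ell$-singular elements lies in $R_K(X)$. An element is $\ell$-singular if its order is divisible by $\ell$.

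**(S5)** Let $r$ be a prime. A subgroup $C\rtimes R$ is *$(K,r)$-elementary* if $C$ is cyclic of order $c$ prime to $r$, and $R$ is an $r$-group acting on $C$ through $\mathrm{Gal}(K(\zeta_c)/K)\le(\mathbb Z/c)^\times$. By the Witt–Berman theorem, $n\cdot1_X$ is a sum of elements induced from the groups $R_K(E)$, with $E$ of this form, for some $n$ prime to $r$. Hence, if $\xi|_E\in R_K(E)$ for all such $E$, then $n\xi\in R_K(X)$.

Given $\alpha\in\mathrm{Aut}(X)$, put $\chi^\dagger=\bar\chi\circ\alpha$. Part (a) below is the usual proof of the Brauer–Speiser theorem, twisted by $\alpha$; compare [Go2]. Part (b) is its local form.

**Lemma 2.1.**

(a) *We have $[\chi^\dagger]=-[\chi]$ over $\mathbb Q(\chi)$. If $\chi^\dagger$ is $\mathrm{Aut}(X)$-conjugate to $\chi$, then $m(\chi)\le2$.*

(b) *Let $K=\mathbb Q_\ell(\chi)$ and $E\le X$. If $\chi$ and $\chi^\dagger$ agree on the $\ell$-singular elements of $E$, then $2\chi|_E\in R_K(E)$.*

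*Proof.* (a) The map $g\mapsto\alpha(g)^{-1}$ extends to a linear anti-automorphism of $\mathbb Q(\chi)X$. It sends the central idempotent $e_{\chi^\dagger}$ to $e_\chi$, so $[\chi^\dagger]=-[\chi]$. Characters conjugate under $\mathrm{Aut}(X)$ have isomorphic components over $\mathbb Q(\chi)$. Under the hypothesis, therefore, $2[\chi]=0$.

(b) Let $\psi\in\mathrm{Irr}(E)$ have multiplicities $a$ in $\chi|_E$ and $b$ in $\chi^\dagger|_E$. Put $c=[\chi]$ and $d=[\psi]$ in $\mathrm{Br}(K(\psi))$. We claim that
$$a(c-d)=0,\qquad b(c+d)=0,\qquad (a-b)d=0.$$

For the first relation, assume $a\neq0$. Let $A$ and $B$ be the simple components belonging to $\chi$ and $\psi$ over $K(\psi)$, and let $e=e_\chi e_\psi$. Then $B$ embeds unitally in $eAe$, which has degree $a\psi(1)$. Its centralizer has degree $a$ and class $c-d$, so $a(c-d)=0$. The second relation follows in the same way, using (a). The third follows from (S4) and (S1), applied to $(\chi-\chi^\dagger)|_E$.

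Fix a prime $r$ and work in the $r$-primary part of the Brauer group. If $v_r(a)\le v_r(b)$, then $b(c-d)=0$, so $2bd=0$ and hence $2ad=0$. Otherwise $a(c+d)=0$, and again $2ad=0$. Thus $m_K(\psi)\mid 2a$, and (S1) applies. ∎

**Corollary 2.2.** *Let $K=\mathbb Q_\ell(\chi)$ and let $r$ be a prime. Suppose that each $(K,r)$-elementary subgroup $E$ satisfies one of the following:*

1. *$\chi$ is real on the $\ell$-singular elements of $E$;*
2. *$E$ lies in a subgroup all of whose irreducible characters have $m_\ell\le2$.*

*Then the $r$-part of $m_\ell(\chi)$ divides $2$.*

*Proof.* In both cases $2\chi|_E\in R_K(E)$, by Lemma 2.1(b) with $\alpha=1$ or by (S1). Apply (S5) and (S1). ∎

The next criterion abstracts a use of torus elements familiar from Gelfand–Graev representations [Oh, Ge2]. Let $\ell$ be odd. An *$\ell$-test subgroup* of $X$ is a subgroup $\langle u\rangle\rtimes H$, where $u\neq1$ is an $\ell$-element and $H$ is a supersolvable $\ell'$-group acting on $\langle u\rangle/\langle u^\ell\rangle$ through squares in $\mathbb F_\ell^\times$. A *splitting element* for it is an element $\tau\in N_X(\langle u\rangle)$ such that:

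* $\tau^{\ell-1}=1$;
* $\tau$ centralizes $H$;
* every element of $H$ acts on $\langle u\rangle$ as a power of $\tau$.

**Lemma 2.3.** *If every $\ell$-test subgroup has a splitting element, then every $\chi\in\mathrm{Irr}(X)$ is realizable over $K=\mathbb Q_\ell(\chi,\sqrt{\ell^*})$. In particular, $m_\ell(\chi)\le2$.*

*Proof.* By (S2), $m_K(\chi)$ is prime to $\ell$. By (S5), it suffices to show that $\chi|_E\in R_K(E)$ for each $(K,r)$-elementary $E$ with $r\ne\ell$. If $\ell\nmid|E|$, use (S4). Otherwise $E=\langle u\rangle\rtimes H$ is a test subgroup, because $\sqrt{\ell^*}\in K$.

Choose a splitting element $\tau$. The overgroup $E\langle\tau\rangle$ is a quotient of $A\times H_0$, where
$$A=\langle u\rangle\rtimes\langle\tau\rangle,\qquad H_0=C_{H\langle\tau\rangle}(u).$$
The characters of the $\ell'$-group $H_0$ have $m_\ell=1$. By Clifford theory, each irreducible character of $A$ is induced from a linear character of a subgroup containing $u$. Its restriction to $\langle\tau\rangle$ is therefore multiplicity-free. All linear characters of $\langle\tau\rangle$ take values in $\mathbb Q_\ell$, so Frobenius reciprocity and (S1) give $m_\ell=1$ for the characters of $A$.

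Thus all irreducible characters of $E\langle\tau\rangle$ have $m_\ell=1$. By (S1), the restriction of $\chi$ to this group, and hence to $E$, is realizable over $K$. ∎

## 3. Dualizing automorphisms

Let $G$ be connected reductive over $\overline{\mathbb F}_p$, with a Steinberg endomorphism $F$. An *opposition* is an algebraic automorphism of $G$ that commutes with $F$ and acts by inversion on some maximal torus.

If $F$ is a Frobenius map, an opposition exists: compose the pinned Chevalley involution with conjugation by an $F$-fixed representative of the longest Weyl group element. If $G$ is semisimple and $-1$ lies in its Weyl group, then conjugation by a suitable element of $G^F$ is an opposition. This also holds for the Suzuki and Ree groups.

**Lemma 3.1** (compare [AM, Lemma 4.1]). *Let $\alpha$ be an opposition and $T$ an $F$-stable maximal torus. Then $\mathrm{ad}(g)\circ\alpha$ inverts $T$ for some $g\in G^F$. Consequently $R_T^G(\theta)^\dagger=R_T^G(\theta)$ for all $\theta\in\mathrm{Irr}(T^F)$.*

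*Proof.* By conjugacy of maximal tori, $\mathrm{ad}(g)\circ\alpha$ inverts $T$ for some $g\in G$. Then so does $\mathrm{ad}(F(g))\circ\alpha$. Hence $F(g)g^{-1}\in C_G(T)=T$. By Lang's theorem, $Tg$ contains an $F$-fixed element. It follows that
$$R_T^G(\theta)\circ\alpha=R_T^G(\theta^{-1})=\overline{R_T^G(\theta)}.\qquad ∎$$

From now until the end of Section 5, $F$ is a Frobenius map. We also write $F$ for the dual Frobenius map. Let $\omega$ be a primitive cube root of unity. We need three known results.

**(L1) Jordan decomposition** ([Lu2, 4.23], [Lu3, 5.1]). Choose a regular embedding $G\subseteq\tilde G$. Let $\chi\in\mathrm{Irr}(G^F)$ lie under $\tilde\chi\in\mathcal E(\tilde G^F,\tilde s)$, and let $s\in G^*$ be the image of $\tilde s$. Put $H=C_{G^*}(s)^\circ$. There is a bijection $\tilde\chi\mapsto\rho$ from $\mathcal E(\tilde G^F,\tilde s)$ to the unipotent characters of $H^F$. It preserves multiplicities in Deligne–Lusztig characters, up to a sign depending only on $\tilde s$. If $(T,\theta)$ is dual to $(T^*,s)$, then
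$$\langle R_T^G(\theta),\chi\rangle=\pm\sum_{\rho'}\langle R_{T^*}^H(1),\rho'\rangle,$$
where $\rho'$ runs over the $C_{G^*}(s)^F$-orbit of $\rho$.

**(L2) Unipotent characters** ([Lu2], [DM, §6], [GM, §4.5]). Call a unipotent character *determined* if no other unipotent character has the same multiplicities in all $R_T(1)$. All unipotent characters of classical groups are determined. In types $E_6$, ${}^2E_6$ and $E_7$, the exceptions are:

* $E_6[\omega^{\pm1}]$ and ${}^2E_6[\omega^{\pm1}]$;
* in $E_7$, the characters $E_7[\pm\xi]$, those in the Harish-Chandra series of $E_6[\omega^{\pm1}]$, and $\phi_{512,11},\phi_{512,12}$.

In types $E_6$ and ${}^2E_6$, the listed characters have character field $\mathbb Q(\omega)$ and all other unipotent characters are rational. In these two types, every algebraic automorphism commuting with $F$ fixes every unipotent character.

Each listed exception has multiplicity $\pm1$ in some $R_T(1)$. For the non-real ones, take a Coxeter torus [Lu1]. For the last two, take a torus of type $w$ with $w$ of order 7. The multiplicity is then the average of the values at $w$ of the two Weyl group characters of degree 512, which is 1.

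**(L3)** *Unipotent characters of simple groups have $m_\ell\le2$ for all $\ell\ne p$.* By [Ge2, §1] they have $m\le2$, except possibly for $E_8[\pm i]$ when $p=5$. The degree polynomials of these two characters are not divisible by $\Phi_{24}$ [Ca, §13.9]. They therefore occur in $R_T(1)$ for a torus of order $\Phi_{24}(q)$. Their multiplicity is $\pm1$, since the relative Weyl group is cyclic [BMM, Theorem 3.2]. As $R_T(1)\in R_{\mathbb Q_\ell}(G^F)$, they have $m_\ell=1$.

**Proposition 3.2.** *In the notation of (L1), if $\rho$ is determined, then $m(\chi)\le2$. In particular, this holds for every $\chi$ when $G$ is classical. If $G$ is classical with connected centre, then $\chi^\dagger=\chi$ for every $\chi$ and every opposition.*

*Proof.* Let $\alpha$ be an opposition of $\tilde G$. It inverts $\tilde G/[\tilde G,\tilde G]$, so it stabilizes $G$. By Lemma 3.1, $\tilde\chi$ and $\tilde\chi^\dagger$ have the same multiplicities in all Deligne–Lusztig characters. They thus lie in the same series. Since $\rho$ is determined, they are equal.

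By Clifford's theorem, $\chi^\dagger$ is $\tilde G^F$-conjugate to $\chi$, and Lemma 2.1(a) applies. For the last assertion, take $\tilde G=G$. ∎

## 4. The defining characteristic

Let $M$ be connected reductive in good characteristic $p$. A cocharacter $\lambda$ defines a parabolic subgroup $P(\lambda)$. For $i\ge1$, let $U_i(\lambda)$ be the subgroup generated by the root subgroups of $\lambda$-weight at least $i$.

For a unipotent element $u\ne1$, consider the cocharacters $\lambda$ of $[M,M]$ with $u\in U_2(\lambda)$. Let $\Lambda(u)$ be the set of those of minimal length for the Killing form. Dynkin–Kostant theory gives the following.

**(D)** *The elements of $\Lambda(u)$ define the same groups $P$ and $U_i$, and are conjugate under $P$. If $U=U_1$, then the $U$-conjugacy class of $u$ is $uU_3$, and $C_U(u)$ is connected.*

For nilpotent elements, see [Pre, Theorem 2.3] and [Ja, §§5.9–5.10]. The statements are insensitive to central isogenies, and transfer to the group by a Springer isomorphism; see [Ta, §§3–4].

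**Lemma 4.1.** *Let $p$ be odd, and let $\langle u\rangle\rtimes H$ be a $p$-test subgroup of $G^F$. Suppose that $H$ normalizes an $F$-stable connected reductive subgroup $M$ that contains $u$ and for which $p$ is good. Then a splitting element exists.*

*Proof.* Apply (D) in $M$. By its definition, $\Lambda(u)$ depends only on $\langle u\rangle$ and is stable under $H$ and $F$. So $P$ and the $U_i$ are also stable under $H$ and $F$. All $\lambda\in\Lambda(u)$ induce the same central cocharacter $\bar\lambda$ of $P/U$. It is therefore fixed by $H$ and defined over the ground field.

Let $\nu$ generate $\mathbb F_p^\times$, and choose an integer $k\equiv\nu^2\pmod p$. Lift $\bar\lambda(\nu)\in(P/U)^F$ to $\tau_0\in P^F$. It acts on $U_2/U_3$ as multiplication by $\nu^2$, so
$$\tau_0u\tau_0^{-1}\in u^kU_3.$$
By (D) for $u^k$, the elements $\tau_0u\tau_0^{-1}$ and $u^k$ are $U$-conjugate. Since $C_U(u^k)$ is connected, they are $U^F$-conjugate by Lang's theorem. Thus some lift $\tau_1\in P^F$ of $\bar\lambda(\nu)$ satisfies $\tau_1u\tau_1^{-1}=u^k$.

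The $p$-group $N=N_{U^F}(\langle u\rangle)$ is normalized by $H$ and $\tau_1$. It contains $\tau_1^{p-1}$ and $[\tau_1,h]$ for all $h\in H$. Hence $N$ is a normal Sylow $p$-subgroup of $\langle N,H,\tau_1\rangle$. By the Schur–Zassenhaus theorem, $H$ lies in a complement to $N$. Let $\tau$ be the element of that complement lying in $\tau_1N$.

Then $\tau^{p-1}=1$, the element $\tau$ centralizes $H$, and it acts as $\nu^2$ on $\langle u\rangle/\langle u^p\rangle$. A $p'$-automorphism of $\langle u\rangle$ is determined by its action on this quotient. So every element of $H$ acts on $\langle u\rangle$ as a power of $\tau$. ∎

**Proof of Theorem C.** If $p$ is good, apply Lemma 4.1 with $M=G$, and then Lemma 2.3.

Otherwise $p=5$ and $G$ has factors of type $E_8$. These split off as direct factors, so we may assume that $G$ is simple of type $E_8$. Let $\langle u\rangle\rtimes H$ be a 5-test subgroup. Then $|H:C_H(u)|\le2$. If $C_H(u)=1$, a generator of $H$ is a splitting element.

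If $C_H(u)\ne1$, supersolvability gives a subgroup $\langle y\rangle\le C_H(u)$ of prime order that is normal in $H$. The element $y$ is semisimple and noncentral. So $M=C_G(y)$ is connected reductive and has no factor of type $E_8$. Thus 5 is good for $M$, and Lemma 4.1 gives a splitting element. Lemma 2.3 completes the proof. ∎

## 5. Theorem B for Frobenius maps

Classical groups are covered by Proposition 3.2, so let $[G,G]$ be simple of exceptional type. We may assume that $[G,G]$ is simply connected, since $G^F$ is a quotient of a finite reductive group with this property and the same root system [GM, 1.7.13]. In type $E_8$ the central torus is a direct factor, and we discard it.

By (S2) and Theorem C, it remains to prove $m_\ell(\chi)\le2$ for a fixed prime $\ell\ge5$ with $\ell\ne p$. Use the notation of (L1), and let $\Psi$ be the root system of $C_{G^*}(s)^\circ$. The next two lemmas hold for any connected reductive $G$.

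**Lemma 5.1.** *Let $D$ be an $F$-stable, simple, simply connected normal subgroup of $G$, with $G/D$ classical. If $\Psi$ contains the component dual to $D$, then $m_\ell(\chi)\le2$.*

*Proof.* The image of $s$ in the adjoint group $D^*$ is trivial, so $\chi$ lies over a unipotent character $\rho_0$ of $D^F$. This character comes from a unique unipotent character of $D_{\rm ad}^F$. Pulling the latter back along $G\to D_{\rm ad}$ gives an extension $\rho_1$ of $\rho_0$ to $G^F$. By Gallagher's theorem, $\chi=\rho_1\eta$ for a unique $\eta\in\mathrm{Irr}((G/D)^F)$.

A Galois automorphism fixing $\chi$ fixes $\rho_0$. It therefore fixes the unipotent character of $D_{\rm ad}^F$, and hence also $\rho_1$ and $\eta$. Thus $[\chi]=[\rho_1]+[\eta]$ over $\mathbb Q_\ell(\chi)$. Both summands are killed by 2, by (L3) and Proposition 3.2. ∎

Let $n$ be the order of $s$, and put $K=\mathbb Q_\ell(\chi)$. Define subgroups of $(\mathbb Z/n)^\times$ by
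$$\Gamma=\mathrm{Gal}(K(\zeta_n)/K),\qquad \Delta=\{k: s^k\text{ is }G^*\text{-conjugate to }s\}.$$
We have $\Delta\cong N_{G^*}(\langle s\rangle)/C_{G^*}(s)$. So $\Delta$ is a subquotient of $N_W(\Psi)/W(\Psi)$, where $W$ is the Weyl group. It is a subgroup when $C_{G^*}(s)$ is connected.

**Lemma 5.2.** *If $\langle R_T^G(\theta),\chi\rangle=\pm1$ for some $(T,\theta)$, then $m_\ell(\chi)$ divides $|\Gamma|$, and $\Gamma\le\Delta$.*

*Proof.* The character $\theta$ has order $n$. The construction by $\ell$-adic cohomology shows that $R_T^G(\theta)\in R_{K(\zeta_n)}(G^F)$. So (S1) gives the first claim. If $k\in\Gamma$, then $\chi$ also occurs in $R_T^G(\theta^k)$. Disjointness of Lusztig series gives $k\in\Delta$. ∎

### Reduction to one case

By Proposition 3.2 and Lemma 5.1, we may assume that $\rho$ is not determined and that $\Psi$ is a proper subsystem with an exceptional component. The possibilities are:

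| Type of $G$ | $\Psi$ | $N_W(\Psi)/W(\Psi)$ |
|---|---|---|
| $E_7$ | $E_6$ | $C_2$ |
| $E_8$ | $E_7A_1$ | $1$ |
| $E_8$ | $E_7,\ E_6A_2,\ E_6A_1$ | $C_2$ |
| $E_8$ | $E_6$ | $S_3\times C_2$ |

Unipotent characters in type $A$ are linear combinations of Deligne–Lusztig characters. Hence the exceptional component of $\rho$ is one of those listed in (L2). Each unipotent character of type $A_1$, $A_2$ or ${}^2A_2$ has a multiplicity $\pm1$, because each irreducible character of $S_2$ or $S_3$ takes a value $\pm1$. So $\rho$ has multiplicity $\pm1$ in some $R_{T^*}^H(1)$.

The orbit of $\rho$ in (L1) is a single character. In type $E_8$ this holds because the centralizer is connected, and in type $E_7$ it follows from (L2). Thus Lemma 5.2 applies and gives $m_\ell(\chi)\le2$ in the first three rows. In particular, **Theorem B is now proved whenever $[G,G]$ has type $E_7$.**

There remains $G=E_8$ with $\Psi=E_6$. Here $m_\ell(\chi)\mid12$, so we must exclude the divisors 4 and 3.

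### The index is not divisible by 4

By Lemma 2.1(a), we may assume that $\chi$ is not real. The centralizer of $s$ is a Levi subgroup. Let $L\le G$ be a dual Levi subgroup, and let $\lambda$ be the linear character of $L^F$ corresponding to $s$, so that $\lambda^n=1$.

For a fixed sign $\varepsilon$, the map
$$\eta\longmapsto\varepsilon R_L^G(\lambda\eta)$$
is a bijection from the unipotent characters of $L^F$ onto $\mathcal E(G^F,s)$. It does not depend on the parabolic subgroup used [BDR, §1.1 and Theorem 1.3].

By Lemma 3.1, some $g\in G^F$ inverts an $F$-stable maximal torus $T$ of $L$. It normalizes $L$ and fixes the unipotent characters of $L^F$, by (L2). It also inverts $\lambda$, since $L^F=T^F[L,L]^F$ and $[L,L]^F$ is perfect. Therefore $R_L^G(\lambda^{-1}\eta)=R_L^G(\lambda\eta)$ for every unipotent $\eta$.

Write $\chi=\varepsilon R_L^G(\lambda\eta)$. If $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ inverts $\zeta_n$, then $\chi^\sigma=\varepsilon R_L^G(\lambda\eta^\sigma)$. Taking $\sigma$ to be complex conjugation shows that $\eta$ is not real. So $\mathbb Q(\eta)=\mathbb Q(\omega)$ by (L2), and
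$$\text{if }\sigma(\zeta_n)=\zeta_n^{-1},\text{ then}\quad \chi^\sigma=\chi\iff\sigma(\omega)=\omega.\tag{1}$$

Suppose that $4\mid m_\ell(\chi)$. Then $4\mid|\Gamma|$. As $\Delta$ is an abelian subgroup of $S_3\times C_2$, we get $\Gamma=\Delta$. Since $-1\in W$, we have $-1\in\Delta$. So some Galois automorphism fixes $\chi$ and inverts $\zeta_n$. By (1) it fixes $\omega$, and hence $3\nmid n$.

We can therefore choose $\sigma$ inverting $\zeta_{4n}$ and fixing $\omega$. By (1), this $\sigma$ fixes $\chi$. It moves $i$, so $i\notin\mathbb Q(\chi)$. This contradicts (S3).

### The index is not divisible by 3

By (S2), we may assume that $\ell\ge7$, so $\ell$ is good for $G$. We verify the hypothesis of Corollary 2.2 for $r=3$.

Let $E=C\rtimes R$ be $(K,3)$-elementary. If $\ell\nmid|E|$, condition 1 is vacuous. Otherwise choose $x\in C$ of order $\ell$. Then $L=C_G(x)$ is a proper $F$-stable Levi subgroup with connected centre. It is normalized by $E$ and contains $C$. It also contains every $\ell$-singular element of $E$, since such an element has $x$ among its powers. Fix an $F$-stable maximal torus $T\le L$.

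*Suppose that $L$ is classical.* An element $g\in G^F$ inverting $T$ induces an opposition of $L$. By Proposition 3.2, this opposition sends every character of $L^F$ to its complex conjugate. It also fixes $\chi|_{L^F}$. Hence $\chi|_{L^F}$ is real, and condition 1 holds.

*Suppose that $L$ has type $E_7$.* Then $|N_G(L):L|=2$. Since $C\le L$ and $|R|$ is odd, we have $E\le L^F$. Condition 2 holds by the case $E_7$ proved above.

*Suppose that $L$ has a component $D$ of type $E_6$.* Let $M$ be generated by $T$, $D$ and the root subgroups for the roots orthogonal to those of $D$. Then $M$ is $F$-stable of type $E_6A_2$ and contains $L$. The stabilizer of the $E_6$ subsystem in $W$ is
$$W(E_6)\times W(A_2)\times\{\pm1\}.$$
So $N_G(L)$ lies in an extension of $M$ of degree 2, and again $E\le M^F$. The group $D$ is simply connected, and all proper subsystems of $E_6$ are classical. Hence every irreducible character of $M^F$ is covered by Proposition 3.2 or Lemma 5.1. Condition 2 holds.

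Thus $3\nmid m_\ell(\chi)$. This proves Theorem B for Frobenius maps. ∎

## 6. Suzuki and Ree groups

Let $G$ be simply connected of type $B_2$, $G_2$ or $F_4$, with $F$ interchanging long and short roots. Then $p\le3$. Fix $\ell\ge5$ and $\chi\in\mathrm{Irr}(G^F)$. We verify the hypothesis of Corollary 2.2 for every prime $r\ne\ell$, which suffices by (S2).

Let $E=C\rtimes R$ be an elementary subgroup as in that corollary. We may assume that there is $x\in C$ of order $\ell$. As before, $L=C_G(x)$ is a proper $F$-stable Levi subgroup, normalized by $E$ and containing its $\ell$-singular elements. It has equally many long and short roots. So either $L$ is a torus, or $G=F_4$ and $L$ has type $A_1\tilde A_1$ or $B_2$. By Lemma 3.1, choose $g\in G^F$ inverting an $F$-stable maximal torus $T\le L$.

If $L$ is a torus, all elements of $L^F$ are real in $G^F$, and condition 1 holds. This settles ${}^2B_2$ and ${}^2G_2$.

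Suppose that $L$ has type $A_1\tilde A_1$, and put $D=[L,L]$. Since $p=2$, the group $D$ has trivial centre, and
$$L^F=D^F\times Z(L)^F,\qquad D^F\cong\mathrm{SL}_2(2^a).$$
The element $g$ inverts $Z(L)$. It normalizes both simple factors of $D$, so it acts on $D$ as conjugation by some $d\in D$. As $Z(D)=1$, we have $d\in D^F$. Every element of $\mathrm{SL}_2(2^a)$ is real, so every element of $L^F$ is real in $G^F$. Condition 1 holds.

Finally, suppose that $L$ has root system $\Sigma$ of type $B_2$. The roots orthogonal to $\Sigma$ form another system $\Sigma'$ of type $B_2$. The corresponding subgroups $D$ and $D'$ are $F$-stable and have trivial centre. They commute, because the only relevant structure constants are $\pm2$. The stabilizer of $\Sigma$ in $W$ is $W(\Sigma)\times W(\Sigma')$, so $N_G(L)\le DD'$. Thus $E\le D^F\times D'^F$, a product of two Suzuki groups. Condition 2 holds by the case ${}^2B_2$.

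This completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

We may assume that $X$ is the universal cover of a nonabelian simple group $S$. Put $Z=Z(X)$. We use the classification and the list of Schur multipliers [GLS, §6.1].

* If $X=G^F$ with $G$ simple and simply connected, Theorem B applies.
* If $S$ is sporadic, all Schur indices of $X$ are at most 2 by [Fe1, Fe2].
* Suppose that $X=2.A_n$. By Schur's character formulas, all characters of $2.S_n$ are rational on $X$. Hence $\bar\chi$ is $2.S_n$-conjugate to $\chi$, and Lemma 2.1(a) applies. See also [Tu1].
* Suppose that $X={}^2F_4(2)'$. The relevant primes are 5 and 13. The singular classes $5A,10A,13A,13B$ are real [ATLAS], so Lemma 2.1(b) applies with $E=X$.

After the exceptional isomorphisms are taken into account, thirteen groups $S$ remain. For each of them, $Z$ is a $\{2,3\}$-group, and the nontrivial Sylow $\ell$-subgroups for $\ell\ge5$ have exponent $\ell$.

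For $x\in S$ of prime order $\ell\ge5$, we have $C_S(x)=\langle x\rangle\times J$, with $J$ as in the following table [ATLAS]. When $J\ne1$, the table gives a subgroup $Y_0\times J$ of $S$ with $x\in Y_0$.

| $S$ | $Z$ | $\ell$ with $J=1$ | Other $\ell$, with $Y_0\times J$ |
|---|---|---|---|
| $A_6$ | $6$ | 5 | |
| $A_7$ | $6$ | 5, 7 | |
| $L_3(4)$ | $4^2\times3$ | 5, 7 | |
| $U_4(3)$ | $4\times3^2$ | 5, 7 | |
| $\mathrm{Sp}_6(2)$ | $2$ | 7 | 5: $S_6\times S_3$ |
| $O_8^+(2)$ | $2^2$ | 7 | 5: $A_5\times A_5$ |
| $U_6(2)$ | $2^2\times3$ | 7, 11 | 5: $S_6\times S_3$ |
| $O_7(3)$ | $6$ | 13 | 5: $S_6\times S_4$; 7: $U_3(3)\times2$ |
| $G_2(3)$ | $3$ | 7, 13 | |
| $G_2(4)$ | $2$ | 13 | 5: $A_5\times A_5$; 7: $L_3(2)\times3$ |
| $F_4(2)$ | $2$ | 13, 17 | 5: $S_6\times S_6$; 7: $L_3(2)\times L_3(2)$ |
| ${}^2E_6(2)$ | $2^2\times3$ | 13, 17, 19 | 5: $A_5\times A_8$; 7: $L_3(2)\times L_3(4)$ or $L_3(4)\times L_3(2)$; 11: $U_6(2)\times S_3$ |
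| $\mathrm{Sz}(8)$ | $2^2$ | 5, 7, 13 | |

Let $\langle u\rangle\rtimes H$ be an $\ell$-test subgroup of $X$, with $\ell\ge5$, and let $x$ be the image of $u$ in $S$. By Lemma 2.3, it suffices to find a splitting element.

**Case 1: $\ell\le11$ and $S\ne\mathrm{Sz}(8)$.** Here $x$ lies in a subgroup $Y\cong\mathrm{PSL}_2(\ell)$ that commutes with $J$. This follows from the table, Sylow's theorem, and these inclusions:

* $A_5$ lies in $A_6$, $A_7$, $L_3(4)$ and $U_4(3)$;
* $L_3(2)\cong\mathrm{PSL}_2(7)$ lies in $A_7$, $L_3(4)$, $U_3(3)$, $U_4(3)$, $\mathrm{Sp}_6(2)$, $O_8^+(2)$, $U_6(2)$ and $G_2(3)$;
* $\mathrm{PSL}_2(11)<U_5(2)<U_6(2)$.

Let $\hat J$ be the preimage of $J$ in $X$, and let $Y_1$ be the derived subgroup of the preimage of $Y$. Then $Y_1$ is a quotient of $\mathrm{SL}_2(\ell)$ and contains $u$. It is perfect, so it commutes with $\hat J$ by the three subgroups lemma.

A generator of a split torus of $\mathrm{SL}_2(\ell)$ gives an element $\tau\in Y_1$ normalizing $\langle u\rangle$ and acting as a generator of the squares in $\mathbb F_\ell^\times$. It satisfies $\tau^{\ell-1}=1$ and $\tau^{(\ell-1)/2}\in Z$. Since $C_X(u)=\langle u\rangle\times\hat J$, we have
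$$H\le\langle u\rangle\langle\tau\rangle\hat J.$$
Modulo $\hat J$, this is a Frobenius group with kernel of order $\ell$. After conjugating $\tau$ by a power of $u$, we may therefore assume that $H\le\langle\tau\rangle\hat J$. Then $\tau$ centralizes $H$ and is a splitting element.

**Case 2: $\ell\ge13$ or $S=\mathrm{Sz}(8)$.** Now $J=1$, and the Sylow 2-subgroup of $Z$ has exponent at most 2. Write $N_X(\langle u\rangle)=\langle u\rangle\rtimes B$, with $HZ\le B$. The quotient $B/Z$ embeds in the cyclic group $\mathrm{Aut}\langle u\rangle$, so $B$ is abelian.

Let $t$ generate $HZ/Z$. Then $t^{(\ell-1)/2}=1$. It suffices to lift $t$ to an element of $B$ of order dividing $\ell-1$, and we do this for each $r$-part $t_r$ separately. If $r\nmid|Z|$, then $t_r$ has a lift of the same order. If $r=2$, any lift of 2-power order works, by the bound on the exponent.

There remains $r=3$ with $S=G_2(3)$, $O_7(3)$ or ${}^2E_6(2)$. In each case, an automorphism $\alpha$ of $X$ inverts the Sylow 3-subgroup $Z_3$ of $Z$; see [ATLAS] and [GLS, §6.3]. As $\langle u\rangle$ is a Sylow subgroup, we may adjust $\alpha$ by an inner automorphism so that it stabilizes $\langle u\rangle$ and $B$. Replacing $\alpha$ by an odd power, we may also assume that it has 2-power order.

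Since $\mathrm{Aut}\langle u\rangle$ is abelian, $\alpha$ acts trivially on $B/Z$. Coprime action on the Sylow 3-subgroup $B_3$ gives
$$B_3=C_{B_3}(\alpha)\times[B_3,\alpha]=C_{B_3}(\alpha)\times Z_3.$$
So $t_3$ also has a lift of the same order, and a splitting element exists.

In both cases $m_\ell(\chi)\le2$ for all $\chi\in\mathrm{Irr}(X)$ and all $\ell\ge5$. By (S2), Theorem A follows. ∎
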